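\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathscr W}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Multiple Vector Valued Inequalities via Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the multiple vector-valued inequalities of Benea and
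Muscalu for the bilinear Hilbert transform $BHT$, infinite exponents included.
The trilinear form is written as the integral of a $3\times3$ determinant, which
is controlled by the dissipation of a scalar energy along the heat flow. There
are no tiles and no trees, and the boundedness of the scalar operator is not
assumed. The deepest results used in the proof are the Hausdorff--Young
inequality and the Hardy--Littlewood maximal theorem.
\end{abstract}

\maketitle

\section{Introduction}

Vector-valued inequalities for the bilinear Hilbert transform
\[
BHT(f,g)(x)=p.v.\int_\R f(x-y)g(x+y)\frac{dy}{y}
\]
arise in the study of multi-parameter operators and of iterated Fourier
integrals. The scalar theory rests on the following result.

\begin{theorem}[Lacey, Thiele \cite{LT}]\label{thm:LT}
If $1<p,q\le\infty$, $\frac1p+\frac1q=\frac1s$ and $\frac23<s<\infty$, then
$BHT$ maps $L^p\times L^q$ into $L^s$.
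\end{theorem}

We write $Range(BHT)$ for this set of triples $(p,q,s)$. After earlier work of
Silva \cite{Si}, Benea and Muscalu \cite{BM} extended Theorem \ref{thm:LT} to
functions with values in iterated Lebesgue spaces. Let $(\WW,\mu)$ be the
product of $\sigma$-finite measure spaces $\WW_1,\dots,\WW_n$. For
$R=(r^1,\dots,r^n)$, let $\|\cdot\|_R$ be the norm of
$L^R=L^{r^1}(\WW_1;\dots L^{r^n}(\WW_n)\dots)$. On functions
$f(x,w)=f_w(x)$, the operator $BHT$ acts in $x$, for each fixed $w\in\WW$.

\begin{theorem}[Benea, Muscalu \cite{BM}]\label{thm:main}
Let $n\ge0$, $1<p,q,r_1^i,r_2^i\le\infty$, $0<s<\infty$ and $1\le r^i<\infty$,
with $\frac1p+\frac1q=\frac1s$ and
$\frac1{r_1^i}+\frac1{r_2^i}=\frac1{r^i}$. Suppose that there are
$0\le\theta_1,\theta_2,\theta_3<1$ with sum $1$ such that, for all $i$,
\begin{equation}\label{eq:C}
\frac1p,\frac1{r_1^i}<\frac{1+\theta_1}2,\qquad
\frac1q,\frac1{r_2^i}<\frac{1+\theta_2}2,\qquad
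\frac1{s'},\frac1{(r^i)'}<\frac{1+\theta_3}2,
\end{equation}
where $\frac1{s'}=1-\frac1s$ may be negative. Then
\[
\|BHT(f,g)\|_{L^s(\R;L^R)}\lesssim
\|f\|_{L^p(\R;L^{R_1})}\|g\|_{L^q(\R;L^{R_2})}.
\]
\end{theorem}

We prove the inequality for all $f$ and $g$, uniformly over a family of smooth
truncations. It follows for $BHT$ whenever the principal value exists almost
everywhere, so infinite exponents need no density argument. For $n=0$ the
statement is Theorem \ref{thm:LT}. For $n=1$, condition \eqref{eq:C} says that
$(p,q,s)\in Range(BHT)$, with the following further restrictions:
\begin{itemize}
\item[i)] none, if $r_1,r_2,r'\ge2$;
\item[ii)] $\frac1q,\frac1{s'}<\frac32-\frac1{r_1}$, if $r_1<2$;
\item[iii)] $\frac1p,\frac1{s'}<\frac32-\frac1{r_2}$, if $r_2<2$;
\item[iv)] $\frac1p,\frac1q<\frac12+\frac1r$ and $\frac1{s'}>-\frac1r$, if $r'<2$.
\end{itemize}

\begin{remark}
Theorem \ref{thm:main} is Theorems 7 and 8 of \cite{BM}, in the whole range in
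which they are proved there. Hypothesis \eqref{eq:C} is also the one under which
Benea and Muscalu restate them in \cite[Section 1.2]{BMsurvey}. The statements
printed in \cite{BM} go further in two places: the restriction on $s'$ is
missing from ii) and iii), and for $n\ge2$ the range is said to depend only on
the outermost space. We do not prove these extra cases. Section \ref{sec:range}
shows that the argument of \cite{BM} does not reach them either.
\end{remark}

There are now several proofs of Theorem \ref{thm:main}, or of parts of it. The
helicoidal method \cite{BM,BMsurvey} starts from the size and energy estimates
for collections of tiles. The shortest route known to us starts from the sparse
bound of Culiuc, Di Plinio and Ou \cite{CDO}, and continues either by
extrapolation \cite{CM,LMO} or through a multisublinear maximal function
\cite{CDO,CDO2,LoN}. The difficulty then lies in the sparse bound. Its proof
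uses outer measures \cite{DT} and a localized Carleson embedding \cite{DO},
which in turn needs a selection of trees and a multi-frequency
Calder\'on--Zygmund decomposition.

\begin{question}
Can Theorem \ref{thm:main} be proved without decomposing the phase plane?
\end{question}

The answer is yes. Put $\av{f}{p,I}=(|I|^{-1}\int_I|f|^p)^{1/p}$ and
$M_pf(x)=\sup_{I\ni x}\av f{p,I}$. Given $p_1,p_2,p_3$, let
\[
\M(f_1,f_2,f_3)(x)=\sup_{I\ni x}\prod_{j=1}^3\av{f_j}{p_j,I}.
\]
We prove the following form of the sparse bound by a direct computation.

\begin{theorem}\label{thm:scalar}
Let $1<p_1,p_2,p_3<2$ and $\sum_j1/p_j=2$. Then, for Schwartz functions,
\[
\Big|\int_\R BHT(f_1,f_2)f_3\,dx\Big|\lesssim\|\M(f_1,f_2,f_3)\|_1 .
\]
\end{theorem}

The version with $\sum_j1/p_j<2$ is due to \cite{CDO}. Our proof has three
steps. Let $S$ be the sum of the smoothed Gaussian spectrograms of
$f_1,f_2,f_3$. First, the trilinear form is the integral of a determinant $W$ of
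Wronskian type, and Hadamard's inequality gives $|W|\le S^{1/2}\Delta$. Here
$\Delta$ measures how far the three functions are from having a common local
frequency. Second, the same $\Delta$ appears when a convex function of $S$ is
integrated in the frequency and differentiated in the scale. This bounds $W$ by
a divergence in the upper half-plane. Third, Green's theorem on a stopping time
region leaves only a boundary term, to which Hausdorff--Young applies.

The closest earlier argument is OpenAI's proof of the $L^3$ bound for the
triangular Hilbert transform \cite{OAI}, which builds on the telescoping
identities of Kova\v c \cite{Ko} and Durcik \cite{Du}. The idea of placing
several inputs in one energy, whose heat dissipation controls a form with three
Gaussian derivatives, belongs to that work. Its energy is the trace of the
power $3/2$ of a matrix, and its estimate is global, at the exponents $(3,3,3)$.
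The determinant lets us use a scalar energy, which adapts to unequal exponents
and can be localized. Our formula for the dissipation is also a relative of the
variance identity for sums of Gaussians of Bennett, Carbery and Tao \cite{BCT}.
The passage from Theorem \ref{thm:scalar} to Theorem \ref{thm:main} follows the
idea of \cite{CDO2,LoN}, and we prove it in full.

Section \ref{sec:flow} contains the determinant and the energy inequality.
Theorems \ref{thm:scalar} and \ref{thm:main} are proved in Section
\ref{sec:proofs}. The last two sections, which are not needed for these proofs,
recover the two applications to $BHT$ given in \cite{BM}.

\section{The Heat Flow Method}\label{sec:flow}

\begin{notation}
We fix $p_1,p_2,p_3$ as in Theorem \ref{thm:scalar}, so that $p_j'>2$ and
$\sum_j1/p_j'=1$. We also fix an integer $K>\max_jp_j'/2$, and set
$\kappa=\sqrt K$ and $(\gamma_1,\gamma_2,\gamma_3)=(1,1,-2)$. We write
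$\varphi(y)=(2\pi)^{-1/2}e^{-y^2/2}$ and
$f(x)=\int\hat f(\eta)e^{ix\eta}d\eta$. Implicit constants depend only on the
exponents.
\end{notation}

\subsection{Gaussian Spectrograms}
Let $f_1,f_2,f_3$ be nonzero Schwartz functions. For $x,\xi\in\R$, $t>0$ and
$m=0,1,2$, define
\[
F_{j,m}(x,\xi,t)=\int\hat f_j(\eta)e^{ix\eta}\,z^me^{-z^2/2}\,d\eta,
\qquad z=\frac{t\eta}{\gamma_j}-\xi .
\]
These functions and their $t$-derivatives are Schwartz in $(x,\xi)$, locally
uniformly in $t$. This justifies the differentiations and integrations by parts
below. Note that
\begin{equation}\label{eq:gabor}
F_{j,0}(x,\xi,t)=\int f_j(x+tv/\gamma_j)\varphi(v)e^{-iv\xi}\,dv .
\end{equation}

Let $X=t\partial_x$ and $D=t\partial_t+\xi\partial_\xi$. Dropping the index $j$,
we read off from the definition that
\begin{equation}\label{eq:rules}
\partial_\xi F_0=F_1,\quad \partial_\xi F_1=F_2-F_0,\quad DF_0=-F_2,\quad
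XF_m=i\gamma(F_{m+1}+\xi F_m).
\end{equation}
Hence the spectrogram $u=|F_0|^2$ satisfies $Du=-2\re F_2\bar F_0$ and
\begin{equation}\label{eq:u}
\begin{aligned}
\partial_\xi u&=2\re F_1\bar F_0, &
\partial_\xi^2u&=2|F_1|^2+2\re F_2\bar F_0-2u,\\
Xu&=-2\gamma\im F_1\bar F_0, &\qquad
\gamma^{-2}X^2u&=2|F_1|^2-2\re F_2\bar F_0 .
\end{aligned}
\end{equation}

We smooth once more in $x$, with
$\E U(x,\xi,t)=\int U(x+\kappa ty,\xi,t)\varphi(y)\,dy$. This operator commutes
with $X$ and $\partial_\xi$, and the heat equation reads $D\E=\E D+KX^2\E$. Put
\[
S=\sum_j\E u_j>0,\qquad \tilde S=\sum_j\gamma_j^{-2}\E u_j,\qquad
G=\sum_j\E|F_{j,1}|^2 .
\]
Eliminating $\re F_2\bar F_0$ from the formulas above gives
\begin{equation}\label{eq:S}
DS=KX^2S+X^2\tilde S-2G,\qquad
S=2G-\tfrac12\partial_\xi^2S-\tfrac12X^2\tilde S .
\end{equation}

At a given point $(x,\xi,t)$, take the real number
$\lambda=\partial_\xi S/(2S)$ and put $H_j=F_{j,1}-\lambda F_{j,0}$. The number
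$\lambda$ is held fixed when we average in $y$. Define
\begin{equation}\label{eq:Delta}
\Delta=\sum_j\E|H_j|^2=G-\lambda\partial_\xi S+\lambda^2S
=G-\frac{(\partial_\xi S)^2}{4S}.
\end{equation}
Since $\im F_{j,1}\bar F_{j,0}=\im H_j\bar F_{j,0}$ and $|\gamma_j|\ge1$,
\eqref{eq:u} and Cauchy--Schwarz give
\begin{equation}\label{eq:XS}
|X\tilde S|\le2\sqrt{S\Delta}.
\end{equation}

\subsection{A Determinant Model for $BHT$}
Let $\omega$ be the multiple of the third derivative of $e^{-y^2/(1+K)}$ with
$\int_0^\infty\omega=1$. It exists because the second derivative does not vanish
at $0$. For $0<\epsilon<1$, consider the Schwartz kernel
\[
\omega_\epsilon(y)=\int_\epsilon^{1/\epsilon}\omega\Big(\frac yt\Big)\frac{dt}{t^2}
=\int_0^\infty\omega(v)\,\frac{\one_{\{\epsilon v<|y|<v/\epsilon\}}}{y}\,dv
\]
and the operator $B_\epsilon(f,g)(x)=\int f(x-y)g(x+y)\omega_\epsilon(y)\,dy$.
It is an average of sharp truncations of $BHT$. By dominated convergence,
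$B_\epsilon(f,g)(x)\to BHT(f,g)(x)$ as $\epsilon\to0$ wherever the principal
value exists.

Now define $W=\det(A_{j,m})_{1\le j\le3,\ 0\le m\le2}$, where
\[
A_{j,m}(x,\xi,t)=\int F_{j,m}(x+\kappa ty,\xi,t)\,
e^{-i\kappa\gamma_j\xi y}\varphi(y)\,dy .
\]
The function $W$ is trilinear in $(f_1,f_2,f_3)$.

\begin{lemma}\label{lem:det}
We have $|W|\le S^{1/2}\Delta$. Moreover, for a constant $c=c(K)$,
\begin{equation}\label{eq:rep}
\int B_\epsilon(f_1,f_2)f_3\,dx
=c\int_\epsilon^{1/\epsilon}\iint W\,d\xi\,dx\,\frac{dt}t .
\end{equation}
\end{lemma}

\begin{proof}
The determinant is unchanged if its columns $A_0,A_1,A_2$ are replaced by
$A_0$, $A_1-\lambda A_0$, $A_2-\lambda A_1$. By Cauchy--Schwarz, the first two
of these have lengths at most $S^{1/2}$ and $\Delta^{1/2}$. By \eqref{eq:rules},
$(X-i\gamma_j\xi)H_j=i\gamma_j(F_{j,2}-\lambda F_{j,1})$. An integration by
parts in $y$ therefore gives
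\[
A_{j,2}-\lambda A_{j,1}=\frac1{i\kappa\gamma_j}\int H_j(x+\kappa ty,\xi,t)\,
e^{-i\kappa\gamma_j\xi y}\,y\varphi(y)\,dy .
\]
So the third column has length at most $\Delta^{1/2}$, and Hadamard's inequality
proves the first claim.

The map $f_j\mapsto A_{j,m}$ has the multiplier
$z_j^me^{-(1+K\gamma_j^2)z_j^2/2}$, where $z_j=t\eta_j/\gamma_j-\xi$. Thus the
symbol of $W$ is a Vandermonde determinant times a Gaussian. Integration in $x$
restricts it to $\eta_1+\eta_2+\eta_3=0$. On this plane $z_1=z_3-d$ and
$z_2=z_3+d$, with $d=t(\eta_2-\eta_1)/2$, and the symbol equals
\[
-2d^3e^{-(1+K)d^2}e^{-3(1+2K)z_3^2/2}.
\]
Its integral in $\xi$ is a nonzero multiple of $d^3e^{-(1+K)d^2}$. So is
$\int\omega(y)e^{2idy}dy$, which is the symbol belonging to the kernel
$t^{-1}\omega(y/t)$. Integrating against $dt/t$ gives \eqref{eq:rep}.
\end{proof}

\subsection{The Energy Inequality}
When $p_1=p_2=p_3$, the natural energy is $\int S^{3/2}d\xi$. For unequal
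exponents we need a convex function which is flat at $0$ and almost linear at
infinity. We take
\[
\Phi(\sigma)=\sigma\psi(\sigma),\qquad
\psi(\sigma)=\int_0^\sigma\frac{v^{K-2}}{(1+v)^{K-1}}\,dv .
\]
Both are smooth on $[0,\infty)$, and $\Phi''=\frac{K+\sigma}{1+\sigma}\psi'$.
Hence
\begin{equation}\label{eq:Phi}
\psi'\le\Phi''\le K\psi',\qquad \psi\le\Phi'\le K\psi,\qquad
\Phi(\sigma)\le\min\big(\sigma^K,\sigma\log(1+\sigma)\big).
\end{equation}
Below, $\Phi$, $\psi$ and their derivatives are evaluated at $S$ unless another
argument is shown. The \emph{energy} and its \emph{flux} are
\[
e(x,t)=\int\Phi\,d\xi,\qquad
J(x,t)=\int\Big[K\Phi'\,XS+\big(\Phi'-\tfrac12\psi\big)X\tilde S\Big]d\xi .
\]

\begin{proposition}\label{prop:energy}
Let $S_j^*=\int u_j(x+\kappa ty,\xi,t)(1+|y|)\varphi(y)\,dy$. Then
\[
\frac1t\int S^{1/2}\psi'(S)\,|W|\,d\xi\le\partial_xJ-\partial_te
\qquad\text{and}\qquad
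e+|J|\lesssim\sum_j\int\Phi(3S_j^*)\,d\xi .
\]
\end{proposition}

\begin{proof}
Since $-\int\xi\,\partial_\xi[\Phi(S)]\,d\xi=\int\psi S\,d\xi$, we have
$t\partial_te=\int(\Phi'DS+\psi S)\,d\xi$. Insert the two identities
\eqref{eq:S}, and integrate the term $\psi\,\partial_\xi^2S$ by parts. Because
$\Phi'-\psi=S\psi'$, the terms without $X$ add up to
$-2S\psi'G+\frac12\psi'(\partial_\xi S)^2$, which is $-2S\psi'\Delta$ by
\eqref{eq:Delta}. Thus
\[
t\partial_te=\int\Big[K\Phi'X^2S+\big(\Phi'-\tfrac12\psi\big)X^2\tilde S
-2S\psi'\Delta\Big]d\xi,
\]
and consequently
\[
XJ-t\partial_te=\int\Big[2S\psi'\Delta+K\Phi''(XS)^2
+\big(\Phi''-\tfrac12\psi'\big)XS\,X\tilde S\Big]d\xi .
\]
By \eqref{eq:XS} and \eqref{eq:Phi}, the last term in the bracket has modulus at
most
\[
2\Phi''|XS|\sqrt{S\Delta}\le K\Phi''(XS)^2+K^{-1}\Phi''S\Delta
\le K\Phi''(XS)^2+S\psi'\Delta .
\]
The bracket is therefore at least $S\psi'\Delta$, and Lemma \ref{lem:det} gives
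the first inequality.

For the second, an integration by parts gives
$X\E u_j=\kappa^{-1}\int u_j(x+\kappa ty,\xi,t)\,y\varphi(y)\,dy$. So $S$,
$|XS|$ and $|X\tilde S|$ are all at most $S^*=\sum_jS_j^*$. By \eqref{eq:Phi},
the integrands of $e$ and $J$ are $O(\Phi(S^*))$, and
$\Phi(S^*)\le\sum_j\Phi(3S_j^*)$.
\end{proof}

\section{Scalar and Multiple Vector-Valued Estimates}\label{sec:proofs}

\subsection{The Localized Estimate}
For a dyadic interval $I$, with concentric dilates $\tau I$, put
\begin{equation}\label{eq:size}
\square_I=I\times\big(|I|/2,|I|\big],\qquad
a_j(I)=\sup_{\tau\ge1}\tau^{-2}\av{f_j}{p_j,\tau I}.
\end{equation}

\begin{proposition}\label{prop:local}
Let $\T$ be a finite nonempty family of dyadic subintervals of a dyadic interval
$Q$, which contains the parent of each of its members other than $Q$. Let
$\Omega=\bigcup_{I\in\T}\square_I$. Then
\[
\iint_\Omega\int|W|\,d\xi\,\frac{dx\,dt}t\lesssim|Q|\prod_j\max_{I\in\T}a_j(I).
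\]
\end{proposition}

\begin{proof}
By trilinearity, we may assume that the three maxima equal $1$. The region
$\Omega$ is obtained from the square over $Q$ by removing the squares over some
disjoint subintervals, so $\partial\Omega$ has length at most $8|Q|$. By
Proposition \ref{prop:energy} and Green's theorem,
\begin{equation}\label{eq:green}
\iint_\Omega\int S^{1/2}\psi'(S)|W|\,d\xi\,\frac{dx\,dt}t
\lesssim\sum_j\int_{\partial\Omega}\int\Phi(3S_j^*)\,d\xi\,d\ell,
\end{equation}
where $d\ell$ is arc length.

Apply \eqref{eq:green} to the functions $\rho^{-1/p_j'}f_j$, and integrate in
$d\rho$ over $(0,\infty)$. On the left, $W$ becomes $W/\rho$ and $S$ becomes
$S_\rho=\sum_j\rho^{-2/p_j'}\E u_j$. The latter decreases from $\infty$ to $0$,
and $|dS_\rho|/S_\rho\le d\rho/\rho$. Therefore
\[
\int_0^\infty S_\rho^{1/2}\psi'(S_\rho)\frac{d\rho}\rho
\ge\int_0^\infty\sigma^{-1/2}\psi'(\sigma)\,d\sigma>0 .
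\]
On the right, a change of variable gives
$\int_0^\infty\Phi(3\rho^{-2/p_j'}S_j^*)\,d\rho=C_j(S_j^*)^{p_j'/2}$. Here $C_j$
is finite by \eqref{eq:Phi}, since $1<p_j'/2<K$. We obtain
\[
\iint_\Omega\int|W|\,d\xi\,\frac{dx\,dt}t
\lesssim\sum_j\int_{\partial\Omega}\int(S_j^*)^{p_j'/2}\,d\xi\,d\ell .
\]

It remains to bound the inner integral on the right by a constant. Each
$(x,t)\in\partial\Omega$ lies in the closure of some $\square_I$ with $I\in\T$.
For $N\ge1$, the points $x+\kappa ty+tv/\gamma_j$ with $|v|\le N$ lie in
$\tau I$, where $\tau\sim N(1+|y|)$. By \eqref{eq:gabor} and Hausdorff--Young,
splitting the line into the sets $N-1\le|v|<N$,
\[
\|F_{j,0}(x+\kappa ty,\cdot,t)\|_{p_j'}
\lesssim\sum_{N\ge1}\varphi(N-1)N^3(1+|y|)^3a_j(I)\lesssim(1+|y|)^3 .
\]
Minkowski's inequality now gives
$\|S_j^*(x,\cdot,t)\|_{p_j'/2}\lesssim\int(1+|y|)^7\varphi(y)\,dy\lesssim1$.
\end{proof}

\subsection{A Stopping Time}
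The following standard construction (compare \cite{LN}) will be used twice, with
different numbers $a_j(I)$.

\begin{lemma}\label{lem:stop}
Let $C_0\ge1$, and let $a_j(I)\in[0,\infty)$, $j=1,2,3$, be given for the dyadic
subintervals of $Q_0$. Suppose that, for each $Q$ and $j$, the intervals
$I\subseteq Q$ with $a_j(I)>C_0a_j(Q)$ cover at most one sixth of $Q$. Let
$\LL(Q)$ consist of the maximal $I\subseteq Q$ satisfying this inequality for
some $j$, and let $\T(Q)$ consist of the $I\subseteq Q$ contained in no member
of $\LL(Q)$. Then there is a family $\mathcal S$ such that the sets $\T(Q)$,
$Q\in\mathcal S$, partition the dyadic subintervals of $Q_0$, and
\[
\sum_{Q\in\mathcal S}|Q|\prod_ja_j(Q)
\le2\int_{Q_0}\sup_{I\ni x}\prod_ja_j(I)\,dx .
\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the smallest family which contains $Q_0$, and contains
$\LL(Q)$ along with $Q$. An interval $I$ belongs to $\T(Q)$, $Q\in\mathcal S$,
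exactly when $Q$ is the smallest member of $\mathcal S$ containing $I$. The sets
$Q\setminus\bigcup\LL(Q)$, $Q\in\mathcal S$, are disjoint and have measure at
least $|Q|/2$. This gives the inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:scalar}}
We check that Lemma \ref{lem:stop} applies to the numbers \eqref{eq:size}. Let
$I\subseteq Q$ and $\tau\ge1$. If $\tau|I|>|Q|$, put
$\sigma=2\tau|I|/|Q|\le2\tau$. Then $\sigma Q$ contains $\tau I$ and is twice as
long, so $\tau^{-2}\av{f_j}{p_j,\tau I}\le8a_j(Q)$. If $\tau|I|\le|Q|$, then
$\tau I\subseteq2Q$. Hence, for $C_0\ge8$, the inequality $a_j(I)>C_0a_j(Q)$
implies
\[
I\subseteq\{M_{p_j}(f_j\one_{2Q})>C_0a_j(Q)\}.
\]
Since $\av{f_j}{p_j,2Q}\le4a_j(Q)$, the weak type of the maximal function shows
that this set has measure at most $|Q|/6$ when $C_0$ is a large constant.

Next, let $\tau_j\ge1$ and $\tau=\max_j\tau_j$. Since $\sum_j1/p_j=2$,
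\[
\prod_j\tau_j^{-2}\av{f_j}{p_j,\tau_jI}
\le\tau^{-2}\prod_j\tau^{1/p_j}\av{f_j}{p_j,\tau I}
=\prod_j\av{f_j}{p_j,\tau I}.
\]
So $\prod_ja_j(I)\le\M(f_1,f_2,f_3)$ on $I$.

From now on, $\epsilon$ is a negative power of $2$. The boxes $\square_I$ with
$\epsilon<|I|\le1/\epsilon$ partition $\R\times(\epsilon,1/\epsilon]$. Apply
Lemma \ref{lem:stop} to each dyadic $Q_0$ of length $1/\epsilon$, and
Proposition \ref{prop:local} to each nonempty family
$\{I\in\T(Q):|I|>\epsilon\}$, on which $a_j(I)\le C_0a_j(Q)$. By \eqref{eq:rep},
\begin{equation}\label{eq:scalar}
\Big|\int B_\epsilon(f_1,f_2)f_3\,dx\Big|
\lesssim\sum_{Q_0}\sum_{Q\in\mathcal S}|Q|\prod_ja_j(Q)
\le2\|\M(f_1,f_2,f_3)\|_1 .
\end{equation}
Letting $\epsilon\to0$ proves the theorem. \qed

\begin{remark}
The first and last expressions in \eqref{eq:scalar} are continuous on
$L^3\times L^3\times L^3$, because $\omega_\epsilon\in L^1$ and $p_j<3$. So the
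estimate holds for bounded functions of compact support. By truncation and
dominated convergence, it holds for all measurable $f_j$ for which the double
integral on the left converges absolutely.
\end{remark}

\subsection{Iterated Spaces}
The right side of \eqref{eq:scalar} keeps its form when it is integrated in a
parameter.

\begin{proposition}\label{prop:vv}
Let $p_j<r_j\le\infty$ and $\sum_j1/r_j=1$. Let $f_j(x,w)$ be measurable on
$\R\times\WW$, where $\WW$ is $\sigma$-finite, and put
$N_j(x)=\|f_j(x,\cdot)\|_{r_j}$. Then
\[
\int_\WW\|\M(f_{1,w},f_{2,w},f_{3,w})\|_1\,d\mu(w)\lesssim\|\M(N_1,N_2,N_3)\|_1 .
\]
\end{proposition}

\begin{proof}
There are three dyadic grids such that every interval lies in an interval, at
most six times longer, from one of them. So we may restrict the supremum on the
left to one grid. By monotone convergence, we may assume that the $N_j$ are
bounded and that the intervals have bounded length. It then suffices to treat
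the dyadic subintervals of one interval $Q_0$, with the right side integrated
over $Q_0$.

Apply Lemma \ref{lem:stop} with $a_j(I)=\av{N_j}{p_j,I}$ and $C_0=6$, and fix
$Q\in\mathcal S$. Define $g_j(x,w)$ to be $\av{f_{j,w}}{p_j,L}$ on each
$L\in\LL(Q)$, to be $|f_j(x,w)|$ on the rest of $Q$, and to be $0$ outside $Q$.
Then $f_{j,w}$ and $g_{j,w}$ have the same $L^{p_j}$ average on every
$I\in\T(Q)$. Moreover,
\[
\|g_j(x,\cdot)\|_{r_j}\le12\,a_j(Q)\qquad\text{for a.e. }x .
\]
Indeed, on $L$ the left side is at most $a_j(L)$ by Minkowski's inequality, and
the parent of $L$ lies in $\T(Q)$. On the rest of $Q$, use Lebesgue's
differentiation theorem. By H\"older's inequality on $\R\times\WW$ and the
maximal theorem in $x$,
\[
\int_\WW\int_\R\sup_{I\in\T(Q)}\one_I\prod_j\av{f_{j,w}}{p_j,I}\,dx\,d\mu
\le\prod_j\|M_{p_j}g_j\|_{L^{r_j}(\R\times\WW)}\lesssim|Q|\prod_ja_j(Q).
\]
Summing over $Q\in\mathcal S$ finishes the proof.
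\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The inequalities \eqref{eq:C} are strict, so we may assume that all $\theta_j$
are positive. Take $p_j=2/(1+\theta_j)$. Put
\[
N_1(x)=\|f(x,\cdot)\|_{R_1},\qquad N_2(x)=\|g(x,\cdot)\|_{R_2},\qquad
U(x)=\|B_\epsilon(f,g)(x,\cdot)\|_R,
\]
where we may assume that $N_1\in L^p$ and $N_2\in L^q$ are nonzero. Since $N_1$
and $N_2$ are uniformly locally integrable, the function
$\int N_1(x-y)N_2(x+y)|\omega_\epsilon(y)|\,dy$ is locally integrable. It
dominates $U$, and it ensures the absolute convergence required for
\eqref{eq:scalar}.

Let $v\ge0$ be bounded with compact support, and let
$\|h(x,\cdot)\|_{R'}\le v(x)$. Apply \eqref{eq:scalar} for almost every $w$, and
then Proposition \ref{prop:vv} in $w_n,w_{n-1},\dots,w_1$. This gives
\begin{equation}\label{eq:vv}
\int_\WW\Big|\int B_\epsilon(f_w,g_w)h_w\,dx\Big|\,d\mu
\lesssim\|\M(N_1,N_2,v)\|_1 .
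\end{equation}
Choose $h$ so that equality holds in H\"older's inequality for $L^R$, that is,
$\int_\WW B_\epsilon(f,g)h\,d\mu=Uv$. Then
\begin{equation}\label{eq:test}
\int Uv\,dx\lesssim\|\M(N_1,N_2,v)\|_1 .
\end{equation}
By monotone convergence, \eqref{eq:test} holds for every $v\ge0$.

Let $V=M_{p_1}N_1\cdot M_{p_2}N_2$. It is locally bounded away from $0$, and
$\|V\|_s\lesssim\|N_1\|_p\|N_2\|_q$ because $p>p_1$ and $q>p_2$. We claim that
$\|U\|_s\lesssim\|V\|_s$.

If $s\ge1$, then $s'>p_3$. The right side of \eqref{eq:test} is at most
$\int V\,M_{p_3}v\lesssim\|V\|_s\|v\|_{s'}$, and the claim follows by duality.

If $s<1$, take $v=V^{s-1}$. For an interval $I$, put
$b=\av{N_1}{p_1,I}\av{N_2}{p_2,I}$. On $I$ we have $V\ge b$, and hence
$b\av v{p_3,I}\le b^s\le V^s$. Thus $\M(N_1,N_2,v)\le V^s$. Since
$U^s\le UV^{s-1}+V^s$, the claim again follows from \eqref{eq:test}.

This proves the theorem for $B_\epsilon$, uniformly in $\epsilon$. Fatou's lemma
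gives it for $BHT$. \qed

\begin{remark}
The three functions play the same role in the proof of \eqref{eq:vv}. So Theorem
\ref{thm:main} also holds for the two adjoints of $BHT$.
\end{remark}

\subsection{The Range of Exponents}\label{sec:range}
Let $\alpha_j$ be the maximum of $\frac12$ and the numbers which \eqref{eq:C}
compares with $\frac{1+\theta_j}2$. Suitable $\theta_j$ exist exactly when
$\alpha_1+\alpha_2+\alpha_3<2$. Writing this out for $n=1$ gives i)--iv). If all
$r_1^i,r_2^i,(r^i)'$ are at least $2$, it gives $Range(BHT)$ for every $n$.

We return to the two extra assertions printed in \cite{BM}. The proof in
\cite[Section 3.2]{BM} assumes $\frac1p+\frac1q+\frac{1+\theta_3}2>1$, which is
the condition on $s'$ in \eqref{eq:C}. That proof concerns the model operator,
for which the restriction on $s'$ in ii) cannot be dropped. This is shown by a
one-scale example in the spirit of \cite{La}. Let $\phi_m(x)=e^{imx}\phi(x)$,
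where $\phi$ is a Schwartz function with $\|\phi\|_2=1$, $\phi(0)\ne0$ and
spectrum in a small neighborhood of $0$. Let $\delta_m$ be the Rudin--Shapiro
signs, for which $|\sum_{m=1}^N\delta_me^{imx}|\lesssim N^{1/2}$. On
$\WW=[0,2\pi]$, take
\[
f=\sum_{m=1}^Ne^{imw}\phi_m,\qquad g=\sum_{m=1}^N\delta_me^{-imw}\phi_m .
\]
The model sum
$\sum_m\delta_m\langle f_w,\phi_m\rangle\langle g_w,\phi_m\rangle\phi_{2m}$
equals $\sum_{m=1}^N\phi_{2m}$, whose $L^s(L^r)$ norm is $\gtrsim N^{1/s'}$. On
the other hand, $\|f\|_{L^p(L^{r_1})}\lesssim N^{1-1/r_1}$ and
$\|g\|_{L^q(L^{r_2})}\lesssim N^{1/2}$. A uniform bound forces
$\frac1{s'}\le\frac32-\frac1{r_1}$.

Similarly, the induction in \cite[Section 2.5]{BM} carries a single triple
$(\theta_1,\theta_2,\theta_3)$ through all the levels. If only the outermost
space mattered, one could take $\WW_1$ to be a point, with exponents
$(3,3,\frac32)$. This would remove all the restrictions in ii)--iv), which the
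example rules out for the model operator.

\section{Tensor Products with Paraproducts}

Let $P_k$ and $Q_k$ be the multipliers with symbols $\alpha(2^{-k}\cdot)$ and
$\beta(2^{-k}\cdot)$, for fixed $\alpha\in C_c^\infty(\R)$ and
$\beta\in C_c^\infty(\R\setminus\{0\})$. A paraproduct is a finite sum
$\sum_kE_k^3(E_k^1f\cdot E_k^2g)$, where one of the families $E^j$ is $P$ and
the other two are $Q$. The next result is \cite[Theorem 6]{BM}, and we follow
the reduction used there.

\begin{corollary}
For paraproducts $\Pi_1,\dots,\Pi_n$ and $(p,q,s)\in Range(BHT)$, the operator
$BHT\otimes\Pi_1\otimes\dots\otimes\Pi_n$ maps
$L^p(\R^{n+1})\times L^q(\R^{n+1})$ into $L^s(\R^{n+1})$, uniformly in the number
of terms.
\end{corollary}

\begin{proof}
For Schwartz $f$ and $g$, the operator is $\sum_{k\in\mathbb Z^n}E_k^3u_k$, where
$u_k=BHT(E_k^1f,E_k^2g)$ and the $E^j_k$ are now tensor products acting in
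$y\in\R^n$. Give the index $k_i$ the exponents $(\infty,2,2)$, $(2,\infty,2)$ or
$(2,2,1)$, according as $P_{k_i}$ occurs in $E^1$, $E^2$ or $E^3$. Place the
indices of the last kind innermost. This defines $R_1,R_2,R$, for which Theorem
\ref{thm:main} holds in all of $Range(BHT)$.

Let $M^*$ be the composition of the maximal operators in $y_1,\dots,y_n$. We use
three classical facts.
\begin{itemize}
\item[(a)] $M^*$ is bounded on $L^p(\ell^a(\ell^b))$ for $1<p,a,b<\infty$
\cite{RF86}.
\item[(b)] If $u$ has spectrum in $\prod_i[-C2^{k_i},C2^{k_i}]$, its convolution
with an $L^1$-normalized Schwartz bump adapted to the dual box is
$O_\delta((M^*|u|^\delta)^{1/\delta})$ for every $\delta>0$ \cite{ST}.
\item[(c)] A smooth product square function in any subset of the variables is
bounded on $L^p$ for $1<p<\infty$. If it comes from a dyadic partition of unity,
its $L^s$ norm dominates that of the Schwartz function it is applied to, for
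$0<s<\infty$ \cite{Ru}.
\end{itemize}
Suppose that $p,q<\infty$. Bounding the factors $P_{k_i}$ by $M^*$, we get from
(a) and (c) that $\|(E_k^1f)\|_{L^p(\ell^{R_1})}\lesssim\|f\|_p$ and
$\|(E_k^2g)\|_{L^q(\ell^{R_2})}\lesssim\|g\|_q$. Next use (c) in the variables
where $E^3$ acts as $Q$, then (b), and then (a) with $\delta<\min(s,1)$. This
gives $\|\sum_kE_k^3u_k\|_s\lesssim\|(u_k)\|_{L^s(\ell^R)}$. Theorem
\ref{thm:main} for fixed $y$ and H\"older's inequality in $y$ complete this case.

If $p=\infty$, it suffices to bound the first adjoint from $L^q\times L^{q'}$
into $L^1$. It has the same form, with an adjoint of $BHT$, so the same argument
applies. The case $q=\infty$ is symmetric.
\end{proof}

\section{Iterated Fourier Integrals}

For finitely many disjoint intervals $I_k=(a_k,b_k)$, let
\[
T_r(f,g)(x)=\Big(\sum_k\Big|\iint_{a_k<\eta_1<\eta_2<b_k}
\hat f(\eta_1)\hat g(\eta_2)e^{ix(\eta_1+\eta_2)}d\eta_1d\eta_2\Big|^r\Big)^{1/r}.
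\]
The range below, and the deduction, are those in the proof of
\cite[Theorem 10]{BM}.

\begin{corollary}
Let $(p,q,s)\in Range(BHT)$ with $p,q<\infty$. Then
$\|T_r(f,g)\|_s\lesssim\|f\|_p\|g\|_q$ for $r\ge2$. The same holds for
$1\le r<2$ if $\frac1p,\frac1q<\frac12+\frac1{r'}$ and $\frac1s<1+\frac1{r'}$.
\end{corollary}

\begin{proof}
Since $T_r$ decreases in $r$, we may assume that $r\le2$. The hypotheses allow
us to choose $r_1,r_2\in[2,\infty]$ with $\frac1{r_1}+\frac1{r_2}=\frac1r$,
$r_1'<p$ and $r_2'<q$. Let $f_k$ and $g_k$ be the Fourier projections of $f$ and
$g$ onto $I_k$. The $k$-th integral is a fixed linear combination of $f_kg_k$
and $BHT(f_k,g_k)$. By H\"older's inequality and case i) of Theorem
\ref{thm:main},
\[
\|T_r(f,g)\|_s\lesssim\|(f_k)\|_{L^p(\ell^{r_1})}\|(g_k)\|_{L^q(\ell^{r_2})}.
\]
We conclude with Rubio de Francia's inequality \cite{RF85}, which states that
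$\|(f_k)\|_{L^p(\ell^\nu)}\lesssim\|f\|_p$ for $\nu\ge2$ and $\nu'<p<\infty$.
\end{proof}

\end{document}
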